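\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{iconj}[ithm]{Conjecture}
\newtheorem{iquestion}[ithm]{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{iremark}[ithm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Strong Viterbo Conjecture With Cyclic Symmetry]{Twist Maps And The Strong Viterbo Conjecture With Cyclic Symmetry}
\author{Claude}
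\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all normalized symplectic capacities agree on every convex body in $\C^2$ that is invariant under multiplication by a root of unity of order at least four. In particular, these bodies satisfy the Viterbo inequality. Chaidez-Tanny proved that inequality for bodies invariant under the quaternion group. Our result needs only the subgroup generated by $i$, covers every larger order, and replaces the volume bound by an embedding of a ball. The main tool is a criterion, with an optimal torsion hypothesis, for an area-preserving map of the disk to be generated by an almost non-positive Hamiltonian.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{normalized capacity} assigns a size to subsets of $\C^2$ that is monotone under symplectic embeddings, scales like an area, and takes the value $a$ on both the ball and the cylinder
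\[
B(a)=\{\pi|x|^2+\pi|w|^2\le a\}\qquad\text{and}\qquad Z(a)=\{\pi|x|^2\le a\}.
\]
The smallest one is the Gromov width $c_G$ and the largest one is the cylindrical capacity $c_Z$. A convex body $X$ also has a dynamical size $\sys(X)$, the least action of a closed characteristic on $\partial X$. It equals the Ekeland-Hofer-Zehnder capacity, which also serves to define it for non-smooth bodies. The following conjecture guided the study of these invariants for many years.

\begin{iconj}[Strong Viterbo]\label{conj:strong}
All normalized capacities take the same value on a convex body.
\end{iconj}

\noindent Since symplectic embeddings preserve volume, a body $X\subset\C^2$ for which this holds satisfies the \emph{Viterbo inequality}
\begin{equation}\label{eq:viterbo}
\sys(X)^2\le 2\vol(X).
\end{equation}

Conjecture \ref{conj:strong} has been verified for bodies with a suitable circle or torus symmetry \cite{GHR,MRV}, for bodies close to the ball \cite{Ed,ABE}, following the proof of \eqref{eq:viterbo} near the ball in \cite{ABHS1}, and for the product of a symmetric body with its polar \cite{OAI}. In general it is false. Haim-Kislev-Ostrover \cite{HKO} found a convex body violating \eqref{eq:viterbo}, and asked which symmetries restore the inequality. Chaidez-Tanny showed that a finite group is enough.

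\begin{ithm}[Chaidez-Tanny \cite{CT}]\label{thm:CT}
The inequality \eqref{eq:viterbo} holds for convex bodies in the quaternions $\mathbb H=\C^2$ that are invariant under right multiplication by $Q=\{\pm1,\pm I,\pm J,\pm K\}$.
\end{ithm}

\noindent Here $I$ acts as the scalar $i$, while $J$ and $K$ are anti-symplectic. They also asked whether the Gromov width of such a body equals its systole \cite[\S1.6]{CT}.

In this paper, we answer this question and remove the anti-symplectic symmetries from the hypothesis. The result holds for every scalar symmetry of order at least four, even or odd.

\begin{ithm}[Strong Viterbo With Cyclic Symmetry]\label{thm:main}
Let $X\subset\C^2$ be a convex body that is invariant under multiplication by $\zeta=e^{2\pi i/k}$ for some $k\ge4$. Then
\[
c_G(X)=\sys(X)=c_Z(X).
\]
Thus all normalized capacities agree on $X$, and $X$ satisfies the Viterbo inequality.
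\end{ithm}

\noindent The second equality holds for all convex bodies in $\C^2$, by work of Edtmair \cite{Ed} and Abbondandolo-Edtmair-Kang \cite[Cor 1]{AEK}. Our contribution is the first equality, namely a symplectic embedding $B(a)\to X$ for each $a<\sys(X)$.

\subsection{From Convex Bodies To Disk Maps}
Theorem \ref{thm:CT} is deduced from Ivanov's inequality for reversible Finsler metrics on the projective plane \cite{Iv}. Our argument uses maps of the disk in place of Finsler metrics.

If $X$ is uniformly convex, then a shortest Reeb orbit on $\partial X$ bounds a disk-like global surface of section \cite{AEK}. The symmetry provides a $k$th root of the return map, which we call the \emph{root map}. After a small adjustment near the boundary, it has two properties. Its fixed points have non-negative action, because no orbit is shorter than the boundary orbit. Its \emph{torsion}, the average number of turns that tangent vectors make per iterate, is greater than $-2/k$, because $X$ is convex. These notions are defined in Section \ref{subsec:action}. For $k\ge4$, the following theorem then applies.

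\begin{ithm}[Non-Positive Hamiltonians]\label{thm:disk}
Let $\psi$ be a compactly supported area-preserving diffeomorphism of an open round disk $D$. Suppose that $\psi$ has torsion greater than $-1/2$ and that its fixed points have non-negative action. Then for every $\epsilon>0$, the map $\psi$ is the time one map of a Hamiltonian that is compactly supported in $(0,1)\times D$ and bounded above by $\epsilon$.
\end{ithm}

\noindent A Hamiltonian of this kind presents $X$, up to symplectomorphism and an arbitrarily small error, as a domain that contains the ball $B(\sys(X))$. This last step is due to Edtmair \cite{Ed}. He produced the Hamiltonian for maps that are $C^1$-close to the identity or radially monotone, using the generating functions of \cite{ABHS1}. Our root maps need not be close to the identity, and Theorem \ref{thm:disk} asks only for a one-sided bound. The constant $-1/2$ cannot be lowered (Remark \ref{rmk:sharp}).

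\begin{iremark}[Sources]
The proof of Theorem \ref{thm:disk} first converts the torsion bound into a Hamiltonian that is convex in the momentum, in the spirit of Moser's interpolation of twist maps \cite{Mo}. It then uses minimizing chains as in Aubry-Mather theory \cite{Ba}, and the standard smoothing of Hamilton-Jacobi subsolutions by Jensen's inequality (cf.\ \cite{CIPP}). The monotonicity in Lemma \ref{lem:value}(b) is an analogue of the cyclic ordering of distance functions in \cite{Iv}. The root map is the return map of a rational open book on the lens space $\partial X/\langle\zeta\rangle$. Such sections were studied by Schneider \cite{Sc}.
\end{iremark}

\subsection{Applications To $I$-Symmetric And $Q$-Symmetric Bodies}
For convex bodies that are invariant only under $I$, Gutt-Hutchings-Ramos \cite{GHR} showed that $c_Z\le(4/\pi)\,c_G$. Chaidez-Tanny \cite[\S1.2]{CT} obtained $\sys^2\le 2C^2\vol$ for a constant $C<\sqrt{3/2}$, and obtained \eqref{eq:viterbo} conditionally on a non-reversible Pu inequality. The case $k=4$ of Theorem \ref{thm:main} gives the optimal constant in both estimates.

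\begin{icor}[$I$-Symmetric Capacities]
Let $X\subset\mathbb H$ be a convex body invariant under right multiplication by $I$, for instance a $Q$-invariant body. Then every normalized capacity $\mathsf c$ satisfies
\[
\mathsf c(X)=\sys(X)\le\sqrt{2\vol(X)}.
\]
\end{icor}

\subsection{Questions On Smaller Symmetry Groups}
Theorem \ref{thm:main} fails for $k=1$ by \cite{HKO}. We do not settle the two remaining orders.

\begin{iquestion}
Does Theorem \ref{thm:main} hold for $k=3$, and for centrally symmetric bodies in $\C^2$?
\end{iquestion}

\noindent We construct the root map for every $k\ge2$. The assumption $k\ge 4$ is used only in the inequality $-2/k\ge-1/2$. By Remark \ref{rmk:sharp}, the remaining cases need more information about the root map than the two properties above.

\subsection*{Outline}
Section \ref{sec:disk} is about disk maps and proves Theorem \ref{thm:disk}. Section \ref{sec:reeb} collects what we need about convex Reeb flows. The root map is built in Section \ref{sec:root}, and Theorem \ref{thm:main} is deduced in Section \ref{sec:application}.

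\section{Disk Maps}\label{sec:disk}

In this section, we define action and torsion and then prove Theorem \ref{thm:disk}.

\subsection{Action And Torsion}\label{subsec:action}
We write points of $\C=\R^2$ as $p+iq$, and we set $\omega=dp\wedge dq$ and $\lambda=\frac12(p\,dq-q\,dp)$. The same letters denote the standard forms on $\C^2$. The Hamiltonian vector field of $G$ is $i\nabla G$, so that $\dot p=-\partial_qG$ and $\dot q=\partial_pG$. A \emph{disk map} is a compactly supported area-preserving diffeomorphism of $\C$.

\begin{definition}[Action]
The \emph{action} of a disk map $\psi$ is the unique compactly supported function $\sigma_\psi$ with $d\sigma_\psi=\psi^*\lambda-\lambda$.
\end{definition}

\begin{definition}[Torsion]
Let $\rot_\psi:\C\times\R\to\R$ be the unique continuous function that vanishes for large $|x|$ and such that
\[
d\psi_x(e^{i\theta})\quad\text{is a positive multiple of}\quad e^{i(\theta+\rot_\psi(x,\theta))}.
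\]
We say that $\psi$ has \emph{torsion greater than $\kappa$} if $\rot_{\psi^N}>2\pi\kappa N$ everywhere, for some $N\ge1$.
\end{definition}

\noindent The function $\rot_\psi$ is $\pi$-periodic in $\theta$, and $\theta+\rot_\psi(x,\theta)$ has positive $\theta$-derivative. Hence two values of $\rot_\psi(x,\cdot)$ differ by less than $\pi$. Moreover, $\rot_{\psi^N}$ is the $N$th Birkhoff sum of $\rot_\psi$ for the map
\[
\widehat\psi(x,\theta)=\big(\psi(x),\theta+\rot_\psi(x,\theta)\big).
\]

\begin{remark}[Sharpness]\label{rmk:sharp}
Examples of the type used in \cite{ABHS2} show that the constant in Theorem \ref{thm:disk} is optimal. Let $D$ have area one and let $\mu>1$. Smooth the Hamiltonian $\frac12(\pi|x|^2-1)$ near $\partial D$, so that its time one map rotates circles by an angle that falls monotonically from $\pi$ to $0$ in a thin collar. Away from the collar, choose a smooth disk $V$ of area close to $1/2$ that is disjoint from $-V$. Compose with the twist generated by a smoothing of $\mu\cdot(\operatorname{area}(V)-\pi|y|^2)$, in a round Darboux chart $y$ of $V$, and with the symmetric twist of $-V$.

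The resulting map has torsion greater than any number below $1/2-\mu$. Its fixed points are the origin, with action near $1/2$, and points of action zero. The integral $\iint G\,\omega\,dt$ is the same for all compactly supported generating Hamiltonians $G$, since it is the Calabi invariant. It is close to $(\mu-1)/4>0$, so the conclusion of Theorem \ref{thm:disk} fails.
\end{remark}

For the rest of this section, $\psi$ and $D$ are as in Theorem \ref{thm:disk}, with $D$ centered at the origin. We fix closed concentric disks $D_1$ and $D_2$ with
\[
\operatorname{supp}\psi\subset\operatorname{int}D_1,\qquad D_1\subset\operatorname{int}D_2,\qquad D_2\subset D.
\]

\subsection{Rotating Foliations}
We start by using the torsion bound to write $\psi$ in terms of twist maps. The foliation that is being twisted will depend on time.

\begin{lemma}[Rotating Field]\label{lem:field}
There is a smooth family of unit vector fields $v_t=e^{i\theta_t}$ on $\C$, for $t\in[0,1]$, such that $\partial_t\theta_t<0$, such that $\theta_t=-\pi t$ outside $D_1$, and such that $d\psi(v_1)$ is a negative multiple of $v_0\circ\psi$.
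\end{lemma}

\begin{proof}
Choose $N$ with $\rot_{\psi^N}>-\pi N$ and set
\[
\Theta(x,\theta)=\theta+\frac1N\sum_{j=0}^{N-1}\rot_{\psi^j}(x,\theta).
\]
Then $\partial_\theta\Theta>0$, $\Theta(x,\theta+\pi)=\Theta(x,\theta)+\pi$, and $\Theta=\theta$ outside $D_1$. Moreover,
\begin{equation}\label{eq:Theta}
\Theta\circ\widehat\psi-\Theta=\frac1N\rot_{\psi^N}>-\pi.
\end{equation}
Define smooth functions $\theta_0$ and $\theta_1$ by $\Theta(x,\theta_0(x))=0$ and $\Theta(\widehat\psi(x,\theta_1(x)))=-\pi$. The second equation says that $d\psi(v_1)$ has angle $\theta_0\circ\psi-\pi$. By \eqref{eq:Theta} we have $\Theta(x,\theta_1(x))<0$, so $\theta_1<\theta_0$. Now take $\theta_t=(1-t)\theta_0+t\theta_1$.
\end{proof}

\begin{lemma}[Straightening]\label{lem:straight}
There is a smooth family of area-preserving diffeomorphisms $\Phi_t=(p_t,q_t):\C\to\R^2$ such that $d\Phi_t(v_t)$ is a positive multiple of $\partial_p$ and
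\begin{equation}\label{eq:linear}
|q_t(x)-\im(e^{i\pi t}x)|\le 2r\qquad\text{where $r$ is the radius of $D_1$.}
\end{equation}
\end{lemma}

\begin{proof}
The field $v_t$ has no zeros, so by the Poincar\'e-Bendixson theorem it has no bounded half-orbit. An orbit that leaves $D_1$, forwards or backwards, follows a straight ray from then on. Therefore every orbit crosses the line $\re(e^{i\pi t}x)=-2r$ exactly once. Let $q_t$ be constant along orbits and equal to $\im(e^{i\pi t}x)$ on this line. This gives \eqref{eq:linear}.

If $\ell$ is the flow time from the line, then $(\ell,q_t)$ are global coordinates and $\omega=m\,d\ell\wedge dq_t$ with $m>0$. Set $p_t=\int_0^\ell m\,d\ell$. Since $v_t$ is constant outside $D_1$, the function $m$ is constant along both ends of each orbit. Thus $p_t$ maps each orbit onto $\R$.
\end{proof}

Let $G_t(p,q)$ be a smooth Hamiltonian with $\partial_t\Phi_t=(i\nabla G_t)\circ\Phi_t$, and let
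\[
A_t(x)=\int_0^t\big(p_s\,\partial_sq_s-G_s\circ\Phi_s\big)(x)\,ds.
\]
Hamilton's equations give the following identity of $1$-forms on $\C\times[0,1]$.
\begin{equation}\label{eq:dA}
dA=p_t\,dq_t-p_0\,dq_0-(G_t\circ\Phi_t)\,dt
\end{equation}

\begin{lemma}[Twist]\label{lem:twist}
The Hamiltonian $G_t$ is convex in $p$. Moreover, there is a $\delta\in(0,1/4)$ such that $(q_s,q_t):\C\to\R^2$ is a diffeomorphism whenever $0<t-s<\delta$. The function defined by $h_{s,t}(q_s,q_t)=A_t-A_s$ satisfies
\begin{equation}\label{eq:h}
\partial_1h=-p_s,\qquad\partial_2h=p_t,\qquad\partial_sh=G_s\circ\Phi_s,\qquad\partial_th=-G_t\circ\Phi_t,\qquad\partial_1\partial_2h<0.
\end{equation}
\end{lemma}

\begin{proof}
We have $dq_t(v_t)=0$ and $dp_t(v_t)>0$, so $dq_t(iv_t)>0$. Differentiating the first identity in $t$ and using $\partial_tq_t=\partial_pG_t\circ\Phi_t$ gives
\[
(\partial_p^2G_t\circ\Phi_t)\cdot dp_t(v_t)=-\partial_t\theta_t\cdot dq_t(iv_t)>0.
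\]
Next, choose $\delta$ so that $0<\theta_s-\theta_t<\pi$ whenever $0<t-s<\delta$. Then
\[
dq_t(v_s)=\sin(\theta_s-\theta_t)\cdot dq_t(iv_t)>0.
\]
Hence $(q_s,q_t)$ is a local diffeomorphism, and $p_s$ has positive derivative with respect to $q_t$ when $q_s$ is fixed. This map is proper by \eqref{eq:linear}, so it is a diffeomorphism. Now \eqref{eq:h} follows from \eqref{eq:dA}.
\end{proof}

\begin{lemma}[Closing Up]\label{lem:close}
There are an orientation reversing diffeomorphism $\gamma$ of $\R$ and a smooth function $u$ on $\R$ such that
\begin{equation}\label{eq:close}
q_1(x)=\gamma(a)\quad\text{and}\quad\gamma'(a)\,p_1(x)-u'(a)=p_0(\psi(x))\qquad\text{where}\quad a=q_0(\psi(x)).
\end{equation}
Moreover, $A_1(x)=u(q_0(x))+\sigma_\psi(x)$ for every fixed point $x$ of $\psi$.
\end{lemma}

\begin{proof}
The map $\psi$ preserves orientation and takes the orbits of $v_1$ to the reversed orbits of $v_0$. This gives $\gamma$. The closed form $p_1dq_1-\psi^*(p_0dq_0)$ vanishes on $v_1$, so it equals $d(u\circ q_0\circ\psi)$ for some $u$. This is \eqref{eq:close}. Finally, write $p_0dq_0=\lambda+df$. By \eqref{eq:dA}, after adding a constant to $u$ we have
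\[
A_1=u\circ q_0\circ\psi+\sigma_\psi+f\circ\psi-f.\qedhere
\]
\end{proof}

\subsection{Minimizing Chains}
We next bring in the assumption on the fixed points. Fix a partition $0=t_0<\dots<t_n=t$ with steps less than $\delta$. A \emph{chain} from $a$ to $q$ is a sequence of real numbers $y=(y_0,\dots,y_n)$ with $y_0=a$ and $y_n=q$. Its action is
\[
\mathcal A(y)=\sum_{j=1}^nh_{t_{j-1},t_j}(y_{j-1},y_j).
\]
A chain is \emph{stationary} if $\partial_j\mathcal A(y)=0$ for $0<j<n$. By \eqref{eq:h}, this happens exactly when $y_j=q_{t_j}(x)$ for all $j$ and a single point $x$. We then call $y$ the \emph{chain of $x$}. Its action is $A_t(x)$, and any two consecutive entries determine $x$.

\begin{lemma}[Existence Of Minimizers]\label{lem:exist}
Suppose that $t<1$, or that $t=1$ and $q=\gamma(a)$. Then $\mathcal A$ attains a minimum among the chains from $a$ to $q$. For every partition, this minimum equals
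\[
S(a,t,q):=\min\{A_t(x)\;:\;q_0(x)=a,\ q_t(x)=q\}.
\]
\end{lemma}

\begin{proof}
Let $y$ be a chain from $a$ to $q$. Let the points $x^\pm$ tend to the two ends of the curve $\{q_0=a\}$. By \eqref{eq:linear} we have $q_s(x^\pm)\to\pm\infty$ for $0<s<1$. These points are fixed by $\psi$, so $q_1(x^\pm)=\gamma(a)$. We may thus arrange that their chains satisfy $y^-\le y\le y^+$, strictly at the interior entries.

Let $y^*$ minimize $\mathcal A$ on the compact set of chains from $a$ to $q$ that lie between $y^-$ and $y^+$. Suppose that $y^*_j=y^+_j$ for some $0<j<n$. Minimality gives $\partial_j\mathcal A(y^*)\le0$, whereas $\partial_1\partial_2h<0$ gives $\partial_j\mathcal A(y^*)\ge\partial_j\mathcal A(y^+)=0$. The same argument applies to $y^-$, so $y^*$ is stationary.

Therefore $\mathcal A(y)\ge A_t(x)$ for some $x$ in the closed set $\{q_0=a,\ q_t=q\}$. If $t<1$, this set is compact by \eqref{eq:linear}. If $t=1$, then $A_1=u(a)$ on the part of it outside $D_1$. In both cases $A_t$ attains a minimum on this set.
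\end{proof}

\begin{lemma}[Action Bound]\label{lem:bound}
We have $S(a,1,\gamma(a))=u(a)$ for every $a$. In particular, the chain of any point outside $D_1$ is minimizing for every partition of $[0,1]$.
\end{lemma}

\begin{proof}
The closed set $\{q_1=\gamma\circ q_0\}$ contains $\C-D_1$, and $A_1-u\circ q_0$ vanishes on $\C-D_1$. If the lemma fails, then this function attains a negative minimum on that closed set, at a point $x$. Let $a=q_0(x)$. By Lemma \ref{lem:exist}, the chain of $x$ minimizes $\mathcal A(y)-u(y_0)$ among all chains with $y_n=\gamma(y_0)$. Differentiating in $y_0$ gives
\[
-p_0(x)+\gamma'(a)\,p_1(x)-u'(a)=0.
\]
By \eqref{eq:close}, it follows that $\Phi_0(\psi(x))=\Phi_0(x)$. So $x$ is a fixed point with $\sigma_\psi(x)=A_1(x)-u(a)<0$, contrary to our assumption.
\end{proof}

We say that a function $W(a,q)$ \emph{generates} a map $\Psi:\C\to\R^2$ if
\[
\Psi\circ\Phi_0^{-1}(-\partial_aW,a)=(\partial_qW,q)\qquad\text{for all }(a,q).
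\]
For $t<\delta$ we have $S(a,t,q)=h_{0,t}(a,q)$, and this generates $\Phi_t$. For $1-\delta<t<1$, we define
\[
T(a,t,q)=u(a)-h_{t,1}(q,\gamma(a)).
\]
By \eqref{eq:h} and \eqref{eq:close}, this function generates $\Phi_t\circ\psi^{-1}$. Both $h_{0,t}$ and $T$ have a negative mixed derivative in $(a,q)$, and both solve the Hamilton-Jacobi equation $\mathcal H(W)=0$, where
\[
\mathcal H(W):=\partial_tW+G_t(\partial_qW,q).
\]
Our aim is to pass from $h_{0,t}$ to $T$ through approximate subsolutions. We will do this using $S$. Consider the map
\[
\Pi:\C\times(0,1)\to\R\times(0,1)\times\R\qquad\text{given by}\qquad\Pi(x,t)=(q_0(x),t,q_t(x)).
\]
It is proper by \eqref{eq:linear} and surjective by Lemma \ref{lem:exist}.

\begin{lemma}[Value Function]\label{lem:value}
The function $S$ on $\R\times(0,1)\times\R$ has the following properties.
\begin{itemize}
\item[(a)] It is locally Lipschitz, and $\mathcal H(S)=0$ almost everywhere.
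\item[(b)] It satisfies $\partial_a\partial_qS\le0$ as a distribution.
\item[(c)] The map $\Pi$ is a diffeomorphism from $(\C-D_1)\times(0,1)$ onto an open set $\Omega$. On $\Omega$, the function $S=A\circ\Pi^{-1}$ is smooth and $\partial_a\partial_qS<0$.
\item[(d)] For $t>1-\delta$ we have $S\ge T$, with equality on $\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), work near a given point and use a partition in which only the last time varies. The minimizing chains stay bounded, since $\Pi$ is proper. Thus $S$ is locally the minimum of a compact family of smooth functions, indexed by $(y_1,\dots,y_{n-1})$, and each of these solves $\mathcal H=0$ by \eqref{eq:h}. So $S$ is locally Lipschitz. Wherever it is differentiable, its differential is that of a minimizing member of the family.

For (b), let $a<a'$ and $q<q'$. Take minimizing chains $y$ from $a$ to $q'$ and $y'$ from $a'$ to $q$. Since $\partial_1\partial_2h<0$, the entrywise minimum and maximum satisfy
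\[
S(a,t,q)+S(a',t,q')\le\mathcal A(\min(y,y'))+\mathcal A(\max(y,y'))\le S(a,t,q')+S(a',t,q).
\]

For (c), let $x\notin D_1$, and choose a partition of $[0,1]$ with $t=t_m$ for some $0<m<n$. The chain $y$ of $x$ is minimizing by Lemma \ref{lem:bound}. Hence so is its initial part, and $S(\Pi(x,t))=A_t(x)$. Suppose that $x'$ also realizes the minimum $S(\Pi(x,t))$. Replacing the initial part of $y$ by the chain of $x'$ yields a minimizing chain, which must be stationary. It shares two consecutive entries with the chain of $x$, and two with the chain of $x'$. So $x=x'$, and $\Pi$ is injective on $(\C-D_1)\times(0,1)$.

Suppose next that $d\Pi$ is singular at $(x,t)$, that is, $dq_t(v_0)=0$ at $x$. Set $\xi_j=dq_{t_j}(v_0)$ for $j\le m$ and $\xi_j=0$ for $j>m$. Then $\xi_0=\xi_m=0$, and $\xi$ solves the linearized stationarity equations for $0<j<m$. So the second variation of $\mathcal A$ at $y$, with fixed ends, vanishes on $\xi$. This quadratic form is positive semi-definite, so $\xi$ is in its kernel. The $m$th kernel equation reads $\partial_1\partial_2h\cdot\xi_{m-1}=0$. Thus $\xi_{m-1}=\xi_m=0$, which contradicts Lemma \ref{lem:twist}. This proves the claim about $\Pi$. By \eqref{eq:dA}, on $\Omega$ the map $(a,q)\mapsto(-\partial_aS,a)$ is the local diffeomorphism $\Phi_0\circ(q_0,q_t)^{-1}$. Hence $\partial_a\partial_qS\neq0$ there, and the sign is given by (b).

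For (d), add a final step from $(t,q)$ to $(1,\gamma(a))$ to a minimizing chain and apply Lemma \ref{lem:bound}. On $\Omega$, the result is the chain of a point outside $D_1$, so equality holds.
\end{proof}

\subsection{Construction Of The Hamiltonian}
We can now prove the main result of this section.

\begin{proof}[Proof of Theorem \ref{thm:disk}]
Let $\mathcal I=[\delta/2,1-\delta/2]$. We argue in three steps.

\medskip
\noindent{\bf Step 1.} We first smooth $S$ on $\R\times\mathcal I\times\R$. Consider the sets
\[
C=(\R\times[\delta,1-\delta/2]\times\R)-\Omega\qquad\text{and}\qquad C'=\Pi\big((\C-\operatorname{int}D_2)\times(0,1)\big)\cup\{t\le\delta/2\}.
\]
The set $C$ is compact since $\Pi$ is surjective, $C'$ is closed in $\R\times(0,1)\times\R$ since $\Pi$ is proper, and the two are disjoint. Near each point of $\R\times\mathcal I\times\R$ outside $C$, the function $S$ is smooth with $\mathcal H(S)=0$ and $\partial_a\partial_qS<0$. Choose a compactly supported cutoff $\chi$ that is $1$ near $C$ and $0$ near $C'$. Let $\rho_\eta$ be a standard non-negative mollifier in $(a,t,q)$, and set
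\[
S_\eta=S*\rho_\eta-\eta\,aq\qquad\text{and}\qquad\widetilde S=\chi S_\eta+(1-\chi)S.
\]
On the support of $\chi$, we have $\partial_a\partial_qS_\eta\le-\eta$ by Lemma \ref{lem:value}(b). We also have $\mathcal H(S_\eta)\le O(\eta)$ there. This follows from Lemma \ref{lem:value}(a) and Jensen's inequality, since $G$ is smooth and convex in $p$ and $\partial_qS$ is locally bounded. On the support of $d\chi$, for $t\in\mathcal I$, the functions $S_\eta$ converge to $S$ in $C^2$. It follows that for small $\eta$, the function $\widetilde S$ is smooth on $\R\times\mathcal I\times\R$ and
\[
\partial_a\partial_q\widetilde S<0,\qquad\mathcal H(\widetilde S)\le o(1),\qquad|\widetilde S-S|\le o(1),
\]
where the errors tend to zero uniformly as $\eta\to0$.

\medskip
\noindent{\bf Step 2.} We next interpolate to $T$. Let $\kappa:\mathcal I\to[0,1]$ be smooth and non-decreasing, with $\kappa=0$ for $t\le1-3\delta/4$ and $\kappa(1-\delta/2)=1$. Set
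\[
W=(1-\kappa)\widetilde S+\kappa T.
\]
Then $\partial_a\partial_qW<0$. By the convexity of $G$ in $p$ and Lemma \ref{lem:value}(d), for small $\eta$ we have
\begin{equation}\label{eq:sub}
\mathcal H(W)\le(1-\kappa)\,\mathcal H(\widetilde S)+\kappa'\cdot(T-\widetilde S)\le\epsilon.
\end{equation}
Moreover, $W=S=A\circ\Pi^{-1}$ on $\Pi((\C-D_2)\times\mathcal I)$, a set with compact complement in $\R\times\mathcal I\times\R$.

\medskip
\noindent{\bf Step 3.} Finally, we pass from $W$ to an isotopy. For fixed $t\in\mathcal I$, the maps
\[
(a,q)\mapsto(-\partial_aW,a)\qquad\text{and}\qquad(a,q)\mapsto(\partial_qW,q)
\]
are local diffeomorphisms. For $x\notin D_2$ they send $(q_0(x),q_t(x))$ to $\Phi_0(x)$ and $\Phi_t(x)$ respectively. So they are proper, and hence are diffeomorphisms of $\R^2$. Thus $W$ generates a smooth family of area-preserving diffeomorphisms $\Psi_t:\C\to\R^2$. Its Hamiltonian $K_t$ is given by
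\[
K_t(\partial_qW,q)=-\partial_tW.
\]
By \eqref{eq:sub} we have $G_t-K_t\le\epsilon$. Outside $D_2$, we have $\Psi_t=\Phi_t$ and $K_t\circ\Psi_t=G_t\circ\Psi_t$. At the ends of $\mathcal I$ the function $W$ equals $h_{0,t}$ and $T$ respectively, so
\[
\Psi_{\delta/2}=\Phi_{\delta/2}\qquad\text{and}\qquad\Psi_{1-\delta/2}=\Phi_{1-\delta/2}\circ\psi^{-1}.
\]
Therefore $\Psi_t^{-1}\circ\Phi_t$ is an isotopy from the identity to $\psi$. Its Hamiltonian $(G_t-K_t)\circ\Psi_t$ is supported in $D_2$ and is at most $\epsilon$. To finish, reparametrize time by a smooth surjection $[0,1]\to\mathcal I$ whose derivative lies in $[0,1]$ and vanishes near the ends.
\end{proof}

\section{Convex Reeb Flows}\label{sec:reeb}

In this section, we recall some facts about Reeb flows on convex hypersurfaces, and we put a symmetric body in a convenient form near its shortest orbit. A body $X\subset\C^2$ is \emph{uniformly convex} if $X=\{H\le1\}$ for a positively $2$-homogeneous function $H$ that is smooth, with positive definite Hessian $H''$, away from the origin. We write $Y=\partial X$. The Reeb vector field of $\alpha=\lambda|_Y$ is $R=i\nabla H$.

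\subsection{Rotation}
We trivialize the oriented plane bundle $TY/\R R\simeq\ker\alpha$ by the map
\[
\varpi:TY/\R R\to\C\qquad\text{given by}\qquad\varpi(y)=\det\nolimits_\C(\nabla H,y).
\]
The first claim below is well known (cf.\ \cite{HWZ,CH}). We include the short proof.

\begin{lemma}[Positive Rotation]\label{lem:rotation}
Let $X$ be uniformly convex. Then $\arg\varpi$ has positive derivative along every non-zero trajectory of the linearized Reeb flow. If $\zeta X=X$, then $\varpi(\zeta y)=\zeta^2\varpi(y)$.
\end{lemma}

\begin{proof}
Let $n=\nabla H$. Along the flow we have $\dot n=H''(in)$ and $\dot y=iH''y$, so
\[
\frac{d}{dt}\varpi(y)=\det\nolimits_\C(H''(in),y)+\det\nolimits_\C(n,iH''y).
\]
The right side vanishes for $y=in$. We may thus assume that, at the given time, $y$ is orthogonal to $n$ and $in$. Expanding in the Hermitian orthogonal basis $(n,y)$ gives
\[
\frac{d}{dt}\arg\varpi(y)=\frac{\langle H''(in),in\rangle}{|n|^2}+\frac{\langle H''y,y\rangle}{|y|^2}>0.
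\]
The second claim holds because $\nabla H$ commutes with $\zeta$.
\end{proof}

For the ellipsoid
\[
E(c,b)=\{\pi|x|^2/c+\pi|w|^2/b\le1\},
\]
the Reeb flow is $(e^{2\pi it/c}x,e^{2\pi it/b}w)$. In this case $\arg\varpi$ increases at the constant rate $2\pi(1/c+1/b)$.

\subsection{Symmetric Systoles}
We call a closed Reeb orbit of period $\sys(X)$ a \emph{systolic orbit}. We will use the following known results.

\begin{thm}[Systolic Orbits]\label{thm:known}
Let $X\subset\C^2$ be uniformly convex, and let $z:\R/c\Z\to Y$ be a systolic orbit.
\begin{itemize}
\item[(a)] The orbit $z$ bounds a disk-like global surface of section \cite[Thm 1]{AEK}. In particular, it is unknotted with self-linking number $-1$ \cite[Prop 2.1]{Hr}.
\item[(b)] If $z$ is non-degenerate, then it has Conley-Zehnder index $3$ \cite{Ek,AK}. That is, its rotation number in a global trivialization of $\ker\alpha$ lies in $(1,2)$.
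\item[(c)] If $X$ is invariant under $\zeta=e^{2\pi i/k}$, then $z(t+c/k)=\zeta z(t)$ \cite[Thm 2.3]{AkK}.
\end{itemize}
\end{thm}

\noindent Akopyan-Karasev state (c) as the invariance of the orbit. Their proof gives the form above, since it shows that $z$ is the concatenation of an arc with its images under $\zeta,\dots,\zeta^{k-1}$, in this order.

From now on, we fix $k\ge2$ and $\zeta=e^{2\pi i/k}$.

\begin{definition}[Prepared Body]\label{def:prepared}
A $\zeta$-invariant uniformly convex body $X$ with $\sys(X)=c$ is \emph{prepared} if it has a unique systolic orbit $z$ and the following holds for some $b>c$. There is a $\zeta$-equivariant strict contactomorphism from a neighborhood $U$ of $z$ onto a solid torus $\{|w|<r\}$ in $\partial E(c,b)$, under which the trivializations $\varpi$ of the two bodies are homotopic.
\end{definition}

\noindent The next lemma is an equivariant version of an approximation used in \cite{Ed}.

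\begin{lemma}[Approximation]\label{lem:approx}
Every $\zeta$-invariant convex body is a Hausdorff limit of prepared bodies.
\end{lemma}

\begin{proof}
An invariant body contains the origin in its interior. After approximating it and averaging $H$ over the powers of $\zeta$, we may assume that it is uniformly convex. Multiplying $\alpha$ by an invariant function $f$ amounts to rescaling $Y$ radially by $\sqrt f$. This preserves uniform convexity if $f$ is $C^2$-close to $1$.

After a generic perturbation of this kind, the contact form on $Y/\langle\zeta\rangle$ is non-degenerate and its simple closed orbits have distinct periods. By Theorem \ref{thm:known}(c), each systolic orbit is the preimage of a simple orbit of period $c/k$. So there is a unique systolic orbit $z$, and it is non-degenerate. By Theorem \ref{thm:known}(b), its rotation number with respect to $\varpi$ is $1+c/b$ for some $b>c$. The orbit $\{w=0\}$ of $E(c,b)$ has the same period and the same rotation number.

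Along both orbits, the trivialization $e^{-4\pi it/c}\varpi$ is $\zeta$-invariant by Lemma \ref{lem:rotation} and Theorem \ref{thm:known}(c). With respect to it, both quotient orbits have rotation number
\[
(c/b-1)/k\in(-1/2,0).
\]
They are therefore elliptic. After a homotopy of the two trivializations to suitable symplectic ones, their linearized flows are the same uniform rotation.

Choose Martinet tubes around the quotient orbits that induce these trivializations. These are coordinates $(t,y)\in(\R/\frac ck\Z)\times\C$ near $y=0$ in which the contact forms are $f_0\cdot(dt+\lambda)$ and $f_1\cdot(dt+\lambda)$, with $f_j=1$ and $df_j=0$ along $y=0$. The linearized flow determines the Hessian of $f_j$ along the orbit, so $f_0-f_1=O(|y|^3)$. Using a cutoff at scale $\eta$, we can thus make $f_0$ equal to $f_1$ near the orbit by a change of $C^2$-size $O(\eta)$. The Reeb vector field changes by $O(\eta)$ in $C^1$. Since $z$ is non-degenerate, it remains the unique systolic orbit for small $\eta$. Finally, $\zeta$ acts on the $k$-fold covers of both tubes by $t\mapsto t+c/k$, so the identification of the tubes lifts to the required map.
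\end{proof}

\section{The Root Map}\label{sec:root}

In this section, we associate a disk map to a prepared body, and we estimate its action and torsion.

\subsection{Statement Of Root Map Result}
Fix a prepared body $X$, with $z$, $c$, $b$ and $U$ as in Definition \ref{def:prepared}. We use the coordinates $(x,w)$ of the ellipsoid on $U$. We also set
\[
D=\{x\in\C:\pi|x|^2<c\},\qquad s(x)=c-\pi|x|^2,\qquad\nu=(b/c-1)/k>0.
\]

\begin{thm}[Root Map]\label{thm:root}
There are an area-preserving diffeomorphism $\phi$ of $D$ and a smooth map $P:D\times\R\to Y-z$ with the following properties.
\begin{itemize}
\item[(a)] The map $P$ induces a diffeomorphism from the quotient of $D\times\R$ by $(x,t+1)\sim(\phi^k(x),t)$. It pulls back $\omega$ to the area form of $D$, and for $x$ near $\partial D$ we have
\begin{equation}\label{eq:P}
P(x,t)=\Big(e^{2\pi itb/c}\,x,\ \sqrt{bs(x)/(\pi c)}\;e^{2\pi it}\Big).
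\end{equation}
\item[(b)] We have $\phi=g_1\circ\psi$. Here $g_t$ is the flow of a Hamiltonian $-\beta(s)$ with $\beta\ge0$ and $\beta(s)=\nu s$ near $s=0$, and $\psi$ is a disk map supported in $D$.
\item[(c)] The fixed points of $\psi$ have non-negative action, and $\psi$ has torsion greater than $-2/k$.
\end{itemize}
\end{thm}

\subsection{Construction Of Root Map}
We begin with a symmetric open book.

\begin{lemma}[Open Book]\label{lem:book}
There is a smooth map $\theta:Y-z\to\R/\Z$ with
\[
d\theta(R)>0,\qquad\theta\circ\zeta=\theta+1/k,\qquad\theta=\arg(w)/2\pi\quad\text{near }z.
\]
Its fibers are open disks.
\end{lemma}

\begin{proof}
The orbit $z$ has self-linking number $-1$ both in $Y$ and in $\partial E(c,b)$, and the two global trivializations are homotopic over $U$. So the two Seifert framings agree. It follows that the linking class in $H^1(Y-z;\R)$ is represented by a closed form $\mu$ that equals $d\arg(w)/2\pi$ on a smaller solid torus $U'=\{|w|<r'\}$. By averaging, we can make $\mu$ invariant under $\zeta$.

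The set $Y-U'$ is compact and invariant under the flow. Its orbits therefore return to the surface of section of Theorem \ref{thm:known}(a) in bounded time, and within a compact sub-disk of its interior. Hence the integral of $\mu$ over an orbit segment in $Y-U'$ equals the number of returns, up to a bounded error. So there is an $L$ such that this integral is positive for all segments of duration $L$.

Average $\mu$ under the flow over the times $[0,L]$. The result is a $\zeta$-invariant closed form in the same class. It is unchanged on $U'$ and is positive on $R$. Its periods are integers, so it equals $d\theta$ with $\theta=\arg(w)/2\pi$ on $U'-z$. The function $\theta\circ\zeta-\theta$ is constant, and it equals $1/k$ near $z$.

Finally, $\theta$ is a submersion that is standard near $z$, so it is a fibration. It induces an isomorphism of fundamental groups, since $z$ is unknotted. So its fibers are connected and simply connected.
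\end{proof}

The form $\omega$ is an area form on $\Sigma=\theta^{-1}(0)$, with total area $c$ by Stokes' theorem. Near $z$, the surface $\Sigma$ is the graph $w=\sqrt{bs(x)/(\pi c)}$, and $\omega$ restricts to the area form in $x$. By Moser's theorem, this parametrization extends from a neighborhood of $\partial D$ to an area-preserving diffeomorphism $j:D\to\Sigma$.

Let $P(x,t)$ be the point of the Reeb orbit of $j(x)$ at which $\theta$ has increased by $t$. The \emph{root map} $\phi:D\to D$ is defined by
\[
j(\phi(x))=\zeta^{-1}P(x,1/k).
\]
Then $P(x,t+1/k)=\zeta P(\phi(x),t)$. Since $R$ spans the kernel of $\omega|_Y$, the map $\phi$ preserves area and Theorem \ref{thm:root}(a) holds. Let $\tau(x)$ be the flow time from $j(x)$ to $P(x,1/k)$. Choose $s_0>0$ such that \eqref{eq:P} holds on the collar $\{s\le2s_0\}$. On this collar, $\tau=b/k$ and $\phi$ is the rotation by $2\pi\nu$.

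\begin{lemma}[Action]\label{lem:rootaction}
There is a smooth function $\beta:[0,c]\to[0,\infty)$ with
\[
0\le\beta'\le\nu,\qquad\beta(s)=\nu s\ \text{ near }0,\qquad\beta'=0\ \text{ on }[s_0,c],
\]
such that $\psi=g_1^{-1}\circ\phi$ is a disk map whose fixed points have non-negative action.
\end{lemma}

\begin{proof}
We have $\phi^*j^*\alpha-j^*\alpha=d\tau$. Also, $j^*\alpha=\lambda+df$ for a function $f$ that vanishes on the collar. Therefore
\[
\sigma=\tau-c/k-f\circ\phi+f
\]
satisfies $d\sigma=\phi^*\lambda-\lambda$, and $\sigma=\nu c$ on the collar. If $\phi(x)=x$, then $j(x)$ lies on a closed orbit of period $k\tau(x)$ other than $z$, and so $\sigma(x)>0$. By compactness, $\sigma$ has a positive lower bound $\sigma_0$ on the fixed point set. Choose $\beta$ as in the statement with $\beta\le\sigma_0$.

The map $g_1$ rotates each circle by the angle $2\pi\beta'(s)$, and
\[
g_1^*\lambda-\lambda=d\big((c-s)\beta'+\beta\big).
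\]
It follows that $\psi$ is compactly supported in $D$, with $\sigma_\psi=\sigma-(c-s)\beta'-\beta$. On $\{s\le s_0\}$, this is at least $\nu c-(c-s)\nu-\nu s=0$. On $\{s\ge s_0\}$ we have $\psi=\phi$ and $\sigma_\psi\ge\sigma-\sigma_0$, which is non-negative at fixed points.
\end{proof}

\begin{lemma}[Torsion]\label{lem:roottorsion}
The map $\psi$ has torsion greater than $-2/k$.
\end{lemma}

\begin{proof}
On $\{s\le s_0\}$, the map $\psi^N$ rotates each circle, together with its tangent vectors, by the angle $2\pi N(\nu-\beta'(s))\ge0$. So $\rot_{\psi^N}>-\pi$ there.

It remains to treat the closed invariant disk $D_0=\{s\ge s_0\}$, where $\psi=\phi$. For a non-zero tangent vector $y$ of $D_0$, let $\Delta(y)$ be the total increase of $\arg\varpi$ when $dj(y)$ is carried by the linearized flow for the time $\tau$. By Lemma \ref{lem:rotation} and compactness, $\Delta\ge m$ for some $m>0$. At the end of this time, the vector equals $\zeta\cdot dj(d\phi(y))$ modulo $R$. By the second claim of Lemma \ref{lem:rotation},
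\[
\arg\varpi\big(dj(d\phi(y))\big)-\arg\varpi\big(dj(y)\big)\equiv\Delta(y)-\frac{4\pi}{k}\pmod{2\pi}.
\]
Since $D_0$ is contractible, we can write $\arg\varpi(dj(y))\equiv\arg y+e(y)$ for a continuous real function $e$ on the compact space of tangent directions of $D_0$. This space is connected, so there is a single integer $\ell$ with
\begin{equation}\label{eq:rot}
\rot_\psi(y)=\Delta(y)-\frac{4\pi}{k}+e(y)-e(d\phi(y))+2\pi\ell.
\end{equation}

To find $\ell$, we average \eqref{eq:rot} along an orbit in $\partial D_0$. There $\rot_\psi=2\pi\nu$. The corresponding Reeb orbit stays in a compact subset of $U$, over which $\varpi$ is homotopic to the trivialization of the ellipsoid. So the average of $\Delta$ can be computed in the ellipsoid, where it equals
\[
\frac bk\cdot2\pi\Big(\frac1c+\frac1b\Big)=2\pi\nu+\frac{4\pi}{k}.
\]
Thus $\ell=0$. Summing \eqref{eq:rot} along orbits now gives
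\[
\rot_{\psi^N}\ge N(m-4\pi/k)-2\max|e|\qquad\text{on }D_0.
\]
Hence $\rot_{\psi^N}>-4\pi N/k$ everywhere when $N$ is large.
\end{proof}

\noindent Lemmas \ref{lem:rootaction} and \ref{lem:roottorsion} give parts (b) and (c) of Theorem \ref{thm:root}, which completes its proof.

\section{Application To Ball Embeddings}\label{sec:application}

We now combine Theorems \ref{thm:disk} and \ref{thm:root}, using the model domains of Edtmair \cite{Ed}. As in his work, we need the following theorem of Gromov and McDuff \cite[Thm 9.4.2]{MS}.

\begin{thm}[Gromov-McDuff]\label{thm:GM}
Let $M$ be a connected symplectic $4$-manifold that contains no symplectic sphere of self-intersection $-1$. Suppose that the complement of a compact set $A\subset M$ is identified symplectically with the complement of a compact star-shaped set in $\C^2$. Then for each neighborhood of $A$, there is a symplectomorphism $M\to\C^2$ that agrees with this identification outside the neighborhood.
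\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \cite[Cor 1]{AEK} we have $c_G(X)\le c_Z(X)=\sys(X)$, so it suffices to show that $c_G(X)\ge\sys(X)$. Both sides are monotone and scale like areas, so they are Hausdorff continuous. By Lemma \ref{lem:approx}, we may thus assume that $X$ is prepared. We use the notation of Theorem \ref{thm:root}.

\medskip
\noindent{\bf Step 1.} We first find a suitable Hamiltonian for the return map $\phi^k$. Choose a smaller concentric open disk $D'\subset D$ containing the support of $\psi$, and let $\epsilon>0$ satisfy $k\epsilon<\inf_{D'}s$. Since $k\ge4$, the map $\psi$ has torsion greater than $-1/2$. By Theorem \ref{thm:disk}, it is generated by a Hamiltonian $G\le\epsilon$ with compact support in $(0,1)\times D'$. Then $\phi=g_1\circ\psi$ is the time one map of
\[
L_t=-\beta(s)+G_t\circ g_t^{-1},
\]
and $L_t$ extends smoothly and $1$-periodically to all $t$. Let $l_t$ be its flow. The isotopy $f_t=e^{2\pi it}\,l_{kt}$ ends at $f_1=\phi^k$, and it is generated by the $1$-periodic Hamiltonian
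\[
F_t(x)=-s(x)+k\,L_{kt}(e^{-2\pi it}x).
\]
This Hamiltonian satisfies
\begin{equation}\label{eq:F}
F<0\ \text{ on }D,\qquad F\le-s+k\epsilon,\qquad F=-(1+k\nu)s=-\frac bc\,s\ \text{ near }\partial D.
\end{equation}

\medskip
\noindent{\bf Step 2.} We next build a model of $X$. Let
\[
A=\big\{(x,re^{2\pi it})\;:\;x\in\overline D,\ t\in\R,\ r\ge0,\ \pi r^2\le-F_t(x)\big\}\subset\C^2.
\]
By \eqref{eq:F}, this is a compact contractible domain with smooth boundary. It coincides with $E(c,b)$ for $x$ near $\partial D$, and it contains the ball $B(c-k\epsilon)$. The complement of the circle $\{w=0\}$ in $\partial A$ is parametrized by
\[
P'(x,t)=\Big(f_t(x),\ \sqrt{-F_t(f_t(x))/\pi}\;e^{2\pi it}\Big),\qquad\text{where}\qquad P'(x,t+1)=P'(\phi^k(x),t).
\]
The two components of $P'$ pull back the area form of $\C$ to $\omega+d(F\circ f)\wedge dt$ and $-d(F\circ f)\wedge dt$ respectively. So $P'$ pulls back $\omega$ to the area form of $D$, just as $P$ does. Near $\partial D$, both maps are given by \eqref{eq:P}. Therefore $P'\circ P^{-1}$ extends to a diffeomorphism $Y\to\partial A$ that preserves the restrictions of $\omega$. Near $z$ it is the strict contactomorphism of Definition \ref{def:prepared}, so it also preserves the boundary orientations.

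\medskip
\noindent{\bf Step 3.} By the neighborhood theorem for hypersurfaces \cite{Go}, we can glue $A$ to $\C^2-\operatorname{int}X$ along this diffeomorphism to form a symplectic manifold $M$. Since $A$ is contractible and $Y$ is a $3$-sphere, we have $H_2(M)=0$. Theorem \ref{thm:GM} then provides a symplectic embedding of $A$ into $(1+\epsilon)X$. Hence
\[
(1+\epsilon)^2\,c_G(X)\ge c-k\epsilon.
\]
Letting $\epsilon\to0$ gives $c_G(X)\ge c=\sys(X)$. The inequality \eqref{eq:viterbo} follows, since $\vol(B(a))=a^2/2$.
\end{proof}

\end{document}
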